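\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{open}{Open Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\str}{\mathrm{str}}
\newcommand{\LCS}{\mathsf{LCS}}
\newcommand{\ED}{\mathsf{ED}}
\newcommand{\ID}{\mathsf{ID}}
\newcommand{\NL}{\mathsf{NL}}
\newcommand{\IP}{\mathsf{IP}}
\newcommand{\BPP}{\textsf{BP-Satisfying-Pair}}
\newcommand{\CLASS}{\textsf{BP-Pair-Class}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Edit Distance Meets $\IP=\mathsf{PSPACE}$:\\ Optimal Gaps for Exact to Approximate Reductions}
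\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chen, Goldwasser, Lyu, Rothblum and Rubinstein proved that the closest and furthest pair problems for $\LCS$ are equivalent to their approximate versions, and placed them in an equivalence class, \CLASS. Their strings of length $D$ use a large alphabet and have $\LCS$ at most $\sqrt D$, so their reduction gives no constant gap for edit distance.

We find the best gap that such a reduction can have. For all constants $\alpha^3<\beta<\alpha$, every problem in the class reduces in near-linear time to telling $\LCS\ge\alpha D$ from $\LCS\le\beta D$, over a constant-size alphabet. The exponent $3$ is optimal. For $\beta<\alpha^3$, no reduction that encodes the inputs one at a time exists, and we solve the furthest pair problem in truly subquadratic time. We also prove the following.
\begin{itemize}
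\item For binary edit distance, $(3-\eps)$-approximate closest pair, furthest pair and nearest neighbor search are equivalent to their exact versions, and so is $(2-\eps)$-approximate diameter. For furthest pair and diameter, the factors $3$ and $2$ take only near-linear time.
\item Our reduction turns length $d$ into $2^{\widetilde O(\log^2 d)}$, where the earlier one needed $2^{\widetilde O(\log^4 d)}$.
\item A deterministic truly subquadratic $(3-\eps)$-approximation for the edit distance of two strings would show that $\mathsf{E}^{\mathsf{NP}}$ has no formulas of size $2^{n^{0.49}}$.
\end{itemize}
The main idea is to split each message of an interactive proof into two additive shares, so that the prover's move becomes a cyclic shift of a periodic string.
\end{abstract}

\section{Introduction}

Is an approximate answer to a problem in $\mathsf P$ cheaper than an exact one? A negative answer can be a conditional lower bound, as in the distributed PCP framework \cite{ARW17,Rub18}. It can also be a reduction from the exact problem to its own approximate version. Answers of the second kind need no hypothesis. This matters more than it used to: those of the first kind mostly rest on SETH, and refutations of ETH and SETH were announced in October 2026 (see \cite{Agg26} for an account).

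Chen, Goldwasser, Lyu, Rothblum and Rubinstein \cite{CGLRR19} gave answers of the second kind. Take two lists of $N$ strings of length $D=2^{(\log N)^{o(1)}}$. Their main theorem says that computing the largest (or smallest) $\LCS$ of a pair is equivalent to approximating it within $2^{(\log D)^{1-\Omega(1)}}$, under reductions running in time $N^{1+o(1)}$. Both tasks are equivalent to finding a pair accepted by a given branching program. They call the resulting class \CLASS.

The gap in that theorem is a gap between two very small quantities. The $\LCS$ is $\sqrt D$ for a yes-pair and smaller for a no-pair, and the alphabet grows with $D$. In both cases the edit distance is $(1-o(1))D$. In this paper we move the gap to the scale of $D$ itself, and determine how large it can be there.

\subsection{Exact to Approximate Reduction for Edit Distance}

We start with the consequence for edit distance.

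\begin{theorem}[Informal]\label{thm:intro-ed}
Fix $\eps>0$ and consider strings of length $2^{(\log N)^{o(1)}}$. Exact closest pair under edit distance is equivalent to $(3-\eps)$-approximate closest pair on binary strings, and both belong to \CLASS. The same holds for furthest pair, and for diameter with the factor $2-\eps$. Exact nearest neighbor search is equivalent to $(3-\eps)$-approximate nearest neighbor search.
\end{theorem}

For furthest pair and diameter this locates the threshold exactly, because the triangle inequality gives factors $3$ and $2$ in near-linear time. For closest pair, $3$ is the limit of reductions that encode each input separately.

The best earlier hardness result that we know for closest pair is Rubinstein's \cite{Rub18}. Under SETH, for every $\delta>0$ there is an $\eps>0$ such that factor $1+\eps$ needs time $N^{2-\delta}$. It does not give near-quadratic hardness for any fixed factor above $1$.

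\subsection{Techniques: Interactive Proofs with Shared Messages}

The reduction of \cite{CGLRR19} starts from an $\IP$ communication protocol \cite{AW09} and writes its game tree as two strings, with gadgets from \cite{AR18}. Each bit sent by the prover Merlin doubles the length of the strings and leaves the $\LCS$ unchanged. This is why the $\LCS$ ends up tiny. We need a way for Merlin to choose that wastes almost nothing.

\paragraph*{Merlin as a Cyclic Shift.}
Let Alice write $(x_0x_1\cdots x_{p-1})^M$ and Bob write $(y_0y_1\cdots y_{p-1})^M$, for a large $M$. Deleting a short prefix and suffix makes $x_u$ face $y_{u+s}$ for all $u\in\Z_p$, where $s$ is any shift we like. Almost every block is used. So Merlin can send $s$ almost for free, provided that Alice receives only a share $u$ and Bob only the share $u+s$.

\paragraph*{Checking a Transcript That Neither Player Knows.}
The verifier's checks now concern a transcript that is split between the players. We write the outcome of all checks as one inner product and verify it by sum-check. The messages of that sum-check are shared as well, but they enter only linearly, so the players can work on their shares. After two such stages each player holds a vertex of a small bipartite graph, and it remains to test adjacency.

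\paragraph*{Paths of Length Three.}
Merlin sends, in shares, a set of edges whose odd-degree vertices should be the two given ones. A linear test passes with probability $\alpha^k$ if the set has $k$ edges. Adjacent vertices need one edge and non-adjacent ones need at least three. This is the source of the gap between $\alpha$ and $\alpha^3$. Conversely, composing three alignments of density $\alpha$ gives density at least $\alpha^3$ on average, which yields both the impossibility result and the algorithm.

\subsection*{Our Results in Detail}

\subsection{The Optimal Gap for $\LCS$}

Write $\lambda(x,y)=\LCS(x,y)/D$ for strings of length $D$. The problem $(\alpha,\beta)$-\textsf{Closest} asks whether some pair has $\lambda\ge\alpha$ or all pairs have $\lambda\le\beta$. The problem $(\alpha,\beta)$-\textsf{Furthest} asks whether all pairs have $\lambda\ge\alpha$ or some pair has $\lambda\le\beta$.

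\begin{theorem}[Informal]\label{thm:intro-gap}
Fix constants $0<\beta<\alpha<1$.
\begin{enumerate}
\item If $\beta>\alpha^3$, both problems belong to \CLASS, even over an alphabet of size $O((\beta-\alpha^3)^{-2})$.
\item If $\beta<\alpha^3$, then $(\alpha,\beta)$-\textsf{Furthest} has a randomized algorithm running in time $N^{2-\Omega(1)}\poly(D)$. Moreover, branching programs cannot be reduced to either problem by encoding each input separately.
\end{enumerate}
\end{theorem}

In particular, every constant factor $C$ for $\LCS$ is as hard as the exact problem over an alphabet of size $O(C^3)$. Repeating our construction also recovers the superconstant factors of \cite{CGLRR19} over large alphabets (Corollary~\ref{cor:repeat}).

\subsection{Shorter Strings}

Our reductions map strings of length $d$ to strings of length $2^{O((\log d\log\log d)^2)}$. They run in near-linear time whenever $\log d=o(\sqrt{\log N}/\log\log N)$. The protocol of \cite{CGLRR19} gives length $2^{\widetilde O(\log^4 d)}$, which limits $\log d$ to about $(\log N)^{1/4}$. Section~\ref{sec:length} shows that a space-efficient reduction from branching programs with substantially shorter output would improve Savitch's theorem.

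Consequently, an $O(N^{2-\delta})$ algorithm, on strings of length $N^{o(1)}$, for any approximation problem of Theorem~\ref{thm:class} would decide satisfiability of branching programs of size $2^{o(\sqrt n/\log n)}$ in time $2^{(1-\delta/2+o(1))n}$. The hypothesis that this is impossible is a form of BP-SETH \cite{AHVW16}. We know of no refutation of it, and none of our theorems assumes it.

\subsection{Circuit Lower Bounds from Deterministic Approximation}

For a single pair of strings, a randomized $(1+\eps)$-approximation of edit distance in almost-linear time was recently announced \cite{Ope26}, following \cite{MR26}. Whether any constant factor is possible in deterministic truly subquadratic time is listed as open in \cite{Gor26}. We give a barrier for every factor below $3$.

\begin{theorem}\label{thm:derand}
Suppose that, for some $\eps,\delta>0$, a deterministic algorithm $(3-\eps)$-approximates the edit distance of two binary strings of length $L$ in time $O(L^{2-\delta})$. Then for every $c<1/2$, the class $\mathsf E^{\mathsf{NP}}$ does not have Boolean formulas of size $2^{n^c}$.
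\end{theorem}

Earlier barriers of this type concern the factor $1+o(1)$ \cite{AB17}, or $\LCS$ over large alphabets \cite{AR18,CGLRR19}.

\subsection{Discussion and Open Problems}

Two questions are left unresolved. For closest pair, our optimality result covers only reductions that encode the inputs separately.

\begin{open}
Is $(3+\eps)$-approximate closest pair under edit distance solvable in truly subquadratic time? Is $(\alpha,\beta)$-\textsf{Closest}, for $\beta<\alpha^3$?
\end{open}

Our blow-up in length is still quasi-polynomial. So the two-way equivalences hold for length $2^{(\log N)^{o(1)}}$, as in \cite{CGLRR19}.

\begin{open}
Do the equivalences extend to all lengths $N^{o(1)}$?
\end{open}

\subsection{Related Works}

\paragraph*{Pair Problems.}
SETH-based hardness of approximating the closest $\LCS$ pair appears in \cite{ARW17,Che18}. For edit distance, nearest neighbor search with factor $2^{O(\sqrt{\log D\log\log D})}$ follows from \cite{OR07}. The obstacle that the triangle inequality creates at factor $3$ is discussed in \cite{Rub18}. In Hamming space, $(2-\delta)$-approximate diameter takes time $N^{1+O(\sqrt\delta)+o(1)}\poly(D)$ \cite{AJZ26}, in contrast with Theorem~\ref{thm:intro-ed}.

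\paragraph*{Sources of Our Tools.}
The route from protocols to strings is due to \cite{AR18,CGLRR19}. We use sum-check \cite{LFKN92} in a folding form familiar from \cite{BCCGP16}, and our protocol for branching programs follows the layer-by-layer method of \cite{GKR15}. Cheap cyclic shifts have long been used in lower bounds for edit distance \cite{KN06,AK10,AKO10}. Alphabet reductions like Lemma~\ref{lem:alphabet} appear in \cite{BDGK24}. The inequality behind Lemma~\ref{lem:walk} is classical \cite{AWM60}, and an averaged triangle inequality for $\LCS$ was used in \cite{RSSS19}. To our knowledge, the shared-message simulation and the threshold $\alpha^3$ for pair problems are new.

\subsection*{Organization of this Paper}
Section~\ref{sec:prelim} contains definitions and Section~\ref{sec:outline} the formal statements. Sections~\ref{sec:protocol} to~\ref{sec:strings} give the reduction. Section~\ref{sec:opt} proves optimality. Sections~\ref{sec:ds} and~\ref{sec:derand} treat data structures and derandomization.

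\section{Preliminaries}\label{sec:prelim}

Logarithms are in base $2$, and near-linear means $N^{1+o(1)}$. Input strings of length $D$ have symbols of $O(\log D)$ bits.

\subsection{Strings and Pair Problems}

An \emph{alignment} of $x$ and $y$ is a set of position pairs $(i,j)$ with $x_i=y_j$, strictly increasing in both coordinates. Its largest size is $\LCS(x,y)$. We write $\ED$ for edit distance, and $\ID(x,y)=|x|+|y|-2\LCS(x,y)\ge\ED(x,y)$ for the distance without substitutions.

\begin{definition}
Strings $x,y$ of length $D$ are \emph{$(\gamma,\delta)$-aligned} if we can delete the same number of symbols from each, at most $\delta D$, so that the resulting strings agree in at least $\gamma D$ positions. In particular, $\lambda(x,y)\ge\gamma$.
\end{definition}

In a pair problem we are given lists $A,B$ of $N$ strings and want the optimal value over $A\times B$. The diameter is the largest distance within one list. A $C$-approximation is a value in $[\mathrm{OPT},C\cdot\mathrm{OPT}]$ when minimizing, and in $[\mathrm{OPT}/C,\mathrm{OPT}]$ when maximizing.

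\subsection{Branching Programs}

A (nondeterministic) branching program $P$ of width $W$ and length $T$ is a sequence of matrices $P_0,\dots,P_{T-1}\in\{0,1\}^{W\times W}$, each determined by one input bit. It accepts if the $(0,0)$ entry of their integer product is nonzero. Its size is $S=WT$, which is polynomially related to the measure in \cite{CGLRR19}. We assume that the input has at most $S$ bits and that $S$ is large, padding if needed.

The input is a pair $(a,b)$, held by Alice and Bob, so each $P_i$ is known to one of them. \BPP{} asks whether $P$ accepts some $(a,b)\in A\times B$. \CLASS{} consists of the problems equivalent, under near-linear time reductions, to \BPP{} with $S=2^{(\log N)^{o(1)}}$.

\begin{fact}\label{fact:nl}
For strings of length at most $d$, the predicates $\LCS(a,b)\ge k$ and $\ED(a,b)\le k$ and their negations have branching programs of size $\poly(d)$, constructible in time $\poly(d)$. The number $k$ may be part of Bob's input.
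\end{fact}

Indeed, both predicates are in $\NL$ by guessing the matches or edits from left to right, and $\NL$ is closed under complement \cite{Imm88}. See also \cite[Section 4]{CGLRR19}.

\subsection{Protocols and Folding}

\begin{definition}
A \emph{protocol of cost $t$} produces a public transcript $\tau\in\{0,1\}^t$. Each bit is either a fair coin or is chosen by Merlin, according to a fixed schedule. Merlin knows $a$, $b$ and all earlier bits. The protocol accepts if $F(a,\tau)=G(b,\tau)=1$, for fixed predicates $F$ and $G$. Its value $\val(a,b)$ is the largest acceptance probability that Merlin can achieve. It is \emph{explicit} if $F$ and $G$ can be evaluated in time $2^{O(t)}$.
\end{definition}

Up to dummy moves, the value is the Tropical Similarity of \cite{AR18,CGLRR19}.

We will verify claims of the form $\ip{\varphi,\psi}=c$, where $\varphi,\psi\in\F^{2^k}$ and $\F$ is a finite field. Split the vectors into halves $\varphi=(\varphi_0,\varphi_1)$ and $\psi=(\psi_0,\psi_1)$. In a \emph{folding round}, Merlin names $s_0,s_2\in\F$, then a uniform $r\in\F$ is drawn, and we replace
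\begin{equation}\label{eq:fold}
\varphi\leftarrow\varphi_0+r\varphi_1,\qquad \psi\leftarrow r\psi_0+\psi_1,\qquad c\leftarrow s_0+rc+r^2s_2 .
\end{equation}
After $k$ rounds we have scalars $\varphi^*,\psi^*,c^*$. Here $\varphi^*$ and $\psi^*$ are linear functions of $\varphi$ and $\psi$ respectively, with coefficients that depend only on the coins.

\begin{lemma}\label{lem:fold}
If $\ip{\varphi,\psi}=c$, Merlin can ensure $\varphi^*\psi^*=c^*$. Otherwise this equation holds with probability at most $2k/|\F|$.
\end{lemma}
\begin{proof}
After one round the inner product is $\ip{\varphi_0,\psi_1}+r\ip{\varphi,\psi}+r^2\ip{\varphi_1,\psi_0}$. If the claim is true, Merlin names the two outer coefficients and it stays true. If it is false, this polynomial in $r$ differs from $s_0+rc+r^2s_2$ in its linear coefficient, so the two agree for at most two values of $r$.
\end{proof}

\section{The Gap Theorem and an Outline of the Reductions}\label{sec:outline}

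Throughout, $\Lambda=(\log S\log\log S)^2$.

\begin{theorem}[Gap Theorem]\label{thm:gap}
Fix constants $0<\alpha<1$, $\alpha^3<\beta<\alpha$ and $\delta>0$. There is $\sigma=O((\beta-\alpha^3)^{-2})$, independent of $\delta$, for which the following holds. Let $P$ be a branching program of size $S$, and let $R$ be $P$ or its negation. There are a length $D=2^{O(\Lambda)}$ and maps $X,Y$ into $[\sigma]^D$, computable from $P$ in deterministic time $2^{O(\Lambda)}$, such that for all $a,b$:
\begin{itemize}
\item \textbf{Completeness:} if $R(a,b)=1$, then $X(a)$ and $Y(b)$ are $(\alpha,\delta)$-aligned;
\item \textbf{Soundness:} if $R(a,b)=0$, then $\lambda(X(a),Y(b))\le\beta$.
\end{itemize}
If $\beta>\alpha^2$, then with $\sigma=O((\beta-\alpha^2)^{-2})$ we can also make any two strings $X(a),X(a')$, and any two strings $Y(b),Y(b')$, $(\alpha,\delta)$-aligned.
\end{theorem}

\begin{theorem}[New Members of \CLASS]\label{thm:class}
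There is an absolute constant $\eps_0>0$ such that, for every fixed $0<\eps<1$, the following problems on strings of length $2^{(\log N)^{o(1)}}$ belong to \CLASS:
\begin{enumerate}
\item $(\alpha,\beta)$-\textsf{Closest} and $(\alpha,\beta)$-\textsf{Furthest} over the alphabet $[\sigma]$, for $\alpha,\beta,\sigma$ as in Theorem~\ref{thm:gap};
\item exact or $(3-\eps)$-approximate closest pair and furthest pair under edit distance;
\item exact or $(2-\eps)$-approximate diameter under edit distance;
\item $(1+\eps_0)$-approximate closest pair and furthest pair for $\LCS$.
\end{enumerate}
Items 2 to 4 hold for every alphabet with at least two symbols. All reductions are deterministic. Starting from any of these problems, or an exact $\LCS$ pair problem, on strings of any length $d$, they take time $N\cdot 2^{O((\log d\log\log d)^2)}$.
\end{theorem}

The proof has three steps. Section~\ref{sec:protocol} turns a branching program into a protocol. Section~\ref{sec:games} turns any protocol into a game with shared messages. Section~\ref{sec:strings} turns such a game into strings.

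\section{A Communication Protocol for Branching Programs}\label{sec:protocol}

\begin{theorem}\label{thm:protocol}
Let $P$ have size $S$, and let $R$ be $P$ or its negation. There is an explicit protocol of cost $t=\Theta(\log^2S\log\log S)$ with $\val(a,b)=1$ if $R(a,b)=1$, and $\val(a,b)\le1/\log S$ otherwise.
\end{theorem}

\begin{proof}
Append identity matrices so that $T=2^h$ and $WT\le2S$. Let $\F$ be the field with $2^{\lceil4\log\log S\rceil}$ elements. Let $\K$ be its smallest extension with $|\K|\ge S^2$, and let $\kappa=O(\log S)$ be the degree. Fix an $\F$-basis of $\K$ that starts with $1$. Exhaustive search finds these objects in time $\poly(S)$.

\paragraph{Arithmetization.}
Put $\Delta(\xi)=\mathrm{diag}(1,\xi,\dots,\xi^{W-1})$ and define matrices over $\K[\xi_1,\dots,\xi_h]$ by
\[
Q_{0,i}=P_i,\qquad Q_{j,i}=Q_{j-1,2i}\,\Delta(\xi_j)\,Q_{j-1,2i+1}.
\]
The coefficient of $\xi_j^z$ in $Q_{j,i}[u,v]$ is $Q_{j-1,2i}[u,z]\,Q_{j-1,2i+1}[z,v]$. By induction, $Q_{j,i}[u,v]$ is a nonzero polynomial exactly when there is a path from $u$ to $v$ through the corresponding $2^j$ layers. So $V=Q_{h,0}[0,0]$ is nonzero exactly when $P$ accepts. Its degree is at most $WT<|\K|$.

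If $R=P$, Merlin names $\xi\in\K^h$ and a nonzero $y\in\K$. If $R$ is the negation, $\xi$ is random and $y=0$. When $R(a,b)=1$, Merlin can make $V(\xi)=y$ true. Otherwise it is true with probability at most $WT/|\K|\le2/S$, by the Schwartz--Zippel lemma. It remains to verify this equation.

Unrolling the recursion, $V(\xi)$ is the $(0,0)$ entry of a product $C_0\cdots C_{T-1}$, where $C_i$ is $P_i$ times a public diagonal matrix. Replace every entry of $C_i$ by its $\kappa\times\kappa$ multiplication matrix over $\F$, and call the result $Z_0(i)$. This replacement respects sums and products. Define
\[
Z_j(i)=Z_{j-1}(2i)\,Z_{j-1}(2i+1).
\]
The first $\kappa$ entries of the first column of $Z_h(0)$ are then the coordinates of $V(\xi)$.

\paragraph{The Protocol.}
View $Z_j$ as an array indexed by $(i,u,v)$. A \emph{claim at level $j$} is an equation $\ip{\omega,Z_j}=c$, where $\omega$ and $c$ are determined by the transcript. A random linear combination of the $\kappa$ coordinates of $V(\xi)=y$ gives a claim at level $h$. If $V(\xi)\ne y$, this claim is true with probability $1/|\F|$.

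Given a claim at level $j\ge1$, set
\[
\varphi(i,u,v,z)=\omega(i,u,v)\,Z_{j-1}(2i)[u,z],\qquad \psi(i,u,v,z)=Z_{j-1}(2i+1)[z,v],
\]
padded with zeros to length $2^k$ with $k=O(\log S)$. The claim says that $\ip{\varphi,\psi}=c$. Run $k$ folding rounds. The players do not compute $\varphi^*$ and $\psi^*$, but these are publicly known linear functions of $Z_{j-1}$.

Merlin now names $y_1,y_2\in\F$, and Alice rejects unless $y_1y_2=c^*$. A random $\rho\in\F$ gives the claim $\varphi^*+\rho\psi^*=y_1+\rho y_2$ at level $j-1$. Merlin can keep a true claim true. By Lemma~\ref{lem:fold}, a false claim turns into a true one without rejection with probability at most $(2k+1)/|\F|$.

At level $0$, the sum $\ip{\omega,Z_0}$ is a term known to Alice plus a term known to Bob. Merlin names Bob's term. Bob checks it, and Alice checks that the two terms add up to $c$.

The total error is $2/S+O(\log^2S)/|\F|\le1/\log S$. The cost is $O(h\log|\K|+hk\log|\F|)=O(\log^2S\log\log S)$, and dummy coins pad it to this order. Both predicates take time $\poly(S)$.
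\end{proof}

\section{Shift Games}\label{sec:games}

\begin{definition}
A \emph{shape} is a sequence of finite sets $\Omega_1,\dots,\Omega_m$, called moves. Each is marked as a \emph{coin} or a \emph{shift}, and the set of a shift is a cyclic group. A \emph{table} is a map $f:\Omega_1\times\dots\times\Omega_m\to\Sigma$. We write $f_u$ for its restriction to first coordinate $u$.

Two tables $f,g$ of the same shape have values $\val^-$ and $\val^+$. If $m=0$, both are $1$ when $f=g$ and $0$ otherwise. If the first move is a coin, then $\val^\pm(f,g)=\E_r\val^\pm(f_r,g_r)$. If it is a shift, then
\[
\val^-(f,g)=\max_s\E_u\val^-(f_u,g_{u+s}),\qquad \val^+(f,g)=\max_{u,v}\val^+(f_u,g_v).
\]
\end{definition}

We describe such tables as games. Both players see each coin. In a shift, Alice sees only her share $u$ and Bob only his share $v$. At the end each player outputs a symbol that depends on that player's input and view, and Merlin wins if the symbols are equal. Merlin knows the inputs and the whole history. A \emph{weak} Merlin chooses only $v-u$, with $u$ uniform, and wins with probability $\val^-$. A \emph{strong} Merlin chooses both shares and wins with probability $\val^+$.

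For a prime $p$, let $R_p$ be the relation on $\F_p^2\times\F_p^2$ that holds for $(\varphi,u)$ and $(\psi,v)$ when $\varphi\psi=v-u$. Let $H_p$ be its bipartite graph. It is $p$-regular and has $p^3$ edges.

\begin{lemma}[Shared Folding]\label{lem:shared}
Suppose Alice holds $\varphi\in\F_p^{2^k}$ and Bob holds $\psi\in\F_p^{2^k}$. After $3k$ moves over $\Z_p$, they can hold $x\in\F_p^2$ and $y\in\F_p^2$ respectively, with the following guarantees. If $\ip{\varphi,\psi}=1$, a weak Merlin can ensure $R_p(x,y)$. Otherwise $R_p(x,y)$ holds with probability at most $2k/p$, even for a strong Merlin.
\end{lemma}
\begin{proof}
The players keep the claimed value as $c=v-u$, where Alice holds $u$ and Bob holds $v$. Initially $u=0$ and $v=1$. A round consists of two shifts, with shares $(u_0,v_0)$ and $(u_2,v_2)$, followed by a coin $r$. Each player folds their own vector as in \eqref{eq:fold}, and they update
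\[
u\leftarrow u_0+ru+r^2u_2,\qquad v\leftarrow v_0+rv+r^2v_2.
\]
This is a folding round with $s_0=v_0-u_0$ and $s_2=v_2-u_2$. Either kind of Merlin fixes these differences before $r$ is drawn. Take $x=(\varphi^*,u)$ and $y=(\psi^*,v)$, and apply Lemma~\ref{lem:fold}.
\end{proof}

\begin{lemma}[Path Test]\label{lem:path}
Let $H=(V,E)$ be a connected graph, and let $\alpha\in(0,1)$ be a multiple of $1/t$. There is a shape with $|E|$ shifts over $\Z_2$ and $|E|$ coins over $[t]$, and a table $f^x$ for each $x\in V$, with symbols of $|V|+|E|$ bits, such that
\[
\val^-(f^x,f^y)=\val^+(f^x,f^y)=\alpha^{\mathrm{dist}_H(x,y)}\qquad\text{for all }x,y\in V.
\]
\end{lemma}
\begin{proof}
The shifts give the players $u,v\in\Z_2^E$. The coins then choose $U\subseteq E$, containing each edge independently with probability $1-\alpha$. Let $\partial:\Z_2^E\to\Z_2^V$ send each edge to the sum of its endpoints, and let $e_x$ be the unit vector of $x$. A player with vertex $x$ and shares $u$ outputs $(\partial u+e_x,\ u|_U)$.

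Put $z=u+v$, which either kind of Merlin controls. The outputs agree exactly when $\partial z=e_x+e_y$ and $z$ vanishes on $U$. The second event has probability $\alpha^{|z|}$, where $|z|$ is the Hamming weight. If $x\ne y$, the first condition says that $x$ and $y$ are the only odd-degree vertices in the support of $z$. They then lie in one component of that support, so $|z|\ge\mathrm{dist}_H(x,y)$. A shortest path attains equality. If $x=y$, take $z=0$.
\end{proof}

The graph $H_p$ is connected, since two left vertices with different first coordinates have a common neighbor.

\begin{theorem}\label{thm:game}
Consider an explicit protocol of sufficiently large cost $t$, and let $\alpha\in(0,1)$ be a multiple of $1/t$. There is a shape with at most $10t$ moves, each of size at most $t^2$, and there are tables $f^a,g^b$ with $2t$-bit symbols, computable in time $2^{O(t\log t)}$, such that
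\[
\val^-(f^a,g^b)\ge\alpha\cdot\val(a,b),\qquad \val^+(f^a,g^b)\le\alpha^3+\val(a,b)+6t^{-1/5}.
\]
With $\alpha^2$ in place of $\alpha^3$, we can also ensure $\val^-(f^a,f^{a'})\ge\alpha$ and $\val^-(g^b,g^{b'})\ge\alpha$ for all $a,a',b,b'$.
\end{theorem}

\begin{proof}
The game has four stages.

\paragraph{Sharing the Transcript.}
Run the protocol with each bit of Merlin replaced by a shift over $\Z_2$. Let $z_A,z_B\in\{0,1\}^t$ be the two views. For $z,z'\in\{0,1\}^t$, let $\tau(z,z')$ equal $z$ at the coins and $z\oplus z'$ at the shifts. The transcript is $\tau(z_A,z_B)$. The players form the vectors
\[
\varphi(z,z')=[z=z_A]\cdot F(a,\tau(z,z')),\qquad \psi(z,z')=[z'=z_B]\cdot G(b,\tau(z,z')),
\]
of length $2^{2t}$. Their inner product is $1$ if the transcript is accepting and $0$ otherwise. Only the differences of the shares affect the transcript. So for both kinds of Merlin, the best probability of making the inner product $1$ is $\val(a,b)$.

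\paragraph{First Folding.}
Apply Lemma~\ref{lem:shared} to $\varphi,\psi$ with a prime $p\in[t^{6/5},2t^{6/5}]$. The error is at most $4t^{-1/5}$, and the players end with $x,y\in\F_p^2$.

\paragraph{Second Folding.}
Alice forms the unit vector $e_x$ and Bob forms the $0/1$ vector $(R_p(x'',y))_{x''\in\F_p^2}$. Both are padded to length $2^k$, where $k=\lceil2\log p\rceil$. Their inner product is $1$ if $R_p(x,y)$ holds and $0$ otherwise. Apply Lemma~\ref{lem:shared} with a prime $q\in[kt^{1/5},2kt^{1/5}]$. The error is at most $2t^{-1/5}$. The players end with a left vertex $x'$ and a right vertex $y'$ of $H_q$.

\paragraph{The Path Test.}
Apply Lemma~\ref{lem:path} to $x',y'$ in $H_q$.

\medskip
A weak Merlin can make $x'$ and $y'$ adjacent with probability at least $\val(a,b)$, and then wins with probability $\alpha$. A strong Merlin makes them adjacent with probability at most $\val(a,b)+6t^{-1/5}$. If they are not adjacent, their distance is at least $3$, because the graph is bipartite. This proves both bounds.

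For the last statement, add to $H_q$ all edges inside each side. Non-adjacent vertices are now at distance at least $2$. If both players follow Alice's rule, or both follow Bob's, they finish on the same side, at distance at most $1$.

In either version the graph has $O(q^4)=O(t^{4/5}\log^4t)$ vertices and edges, so at most $t$ of each. The number of moves is at most $t+6t+3k+2t\le10t$. Each table has $2^{O(t\log t)}$ entries, and each entry takes time $2^{O(t)}$.
\end{proof}

\section{Longest Common Subsequence and Edit Distance}\label{sec:strings}

\subsection{From Tables to Strings}

\begin{lemma}\label{lem:strings}
Fix a shape with $m$ moves and an integer $M\ge2$. There is a map $\str$ from tables to strings of the common length
\[
\prod_{\text{coins}}|\Omega_i|\cdot\prod_{\text{shifts}}2M|\Omega_i|,
\]
over an alphabet of size $|\Sigma|\cdot\prod_{\text{coins}}|\Omega_i|\cdot\prod_{\text{shifts}}2$, with the following properties for all $f,g$:
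\begin{enumerate}
\item $\lambda(\str f,\str g)\le\val^+(f,g)$;
\item $\str f$ and $\str g$ are $\big((1-1/M)^m\val^-(f,g),\ m/M\big)$-aligned.
\end{enumerate}
Each symbol of $\str f$ is an entry of $f$ together with tags that depend only on its position.
\end{lemma}

\begin{proof}
We use induction on $m$. For $m=0$, the string is the single symbol $f$. Otherwise put $x_u=\str f_u$ and $y_v=\str g_v$. Write $[c]x$ for $x$ with the tag $c$ attached to every symbol.

\paragraph{Coin Gadgets.}
If the first move is a coin, $\str f$ is the concatenation of the strings $[r]x_r$ over $r\in\Omega_1$, in a fixed order. Blocks with different tags share no symbol, so $\lambda(\str f,\str g)=\E_r\lambda(x_r,y_r)$. This gives the first property. For the second, perform the deletions given by induction inside each pair of blocks.

\paragraph{Shift Gadgets.}
If the first move is a shift over $\Z_p$, let
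\[
\str f=\big([0]x_0\ [1]x_0\ [0]x_1\ [1]x_1\ \cdots\ [0]x_{p-1}\ [1]x_{p-1}\big)^M .
\]
This string has $n=2pM$ blocks.

Take any alignment of $\str f$ and $\str g$. Call $(i,j)$ a \emph{used cell} if a symbol of the $i$th block of $\str f$ is matched into the $j$th block of $\str g$. The used cells form a chain that is nondecreasing in both coordinates. The tags force $i+j$ to be even, so $i+j$ grows by at least $2$ along the chain. As $2\le i+j\le2n$, there are at most $n$ used cells. Each holds at most $\max_{u,v}\LCS(x_u,y_v)$ matches. Hence $\lambda(\str f,\str g)\le\max_{u,v}\lambda(x_u,y_v)$, which gives the first property.

For the second, let $s\in\{0,\dots,p-1\}$ attain the maximum in $\val^-(f,g)$. Delete the last $2s$ blocks of $\str f$ and the first $2s$ blocks of $\str g$. This is at most a $1/M$ fraction of each string. Every remaining block $[c]x_u$ now faces $[c]y_{u+s}$, and the first $M-1$ periods of $\str f$ are intact. Apply the induction hypothesis to the block pairs in those periods. The deleted fraction is at most $m/M$ in total. The agreeing fraction is at least
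\[
(1-1/M)\cdot\E_u\,(1-1/M)^{m-1}\val^-(f_u,g_{u+s})=(1-1/M)^m\val^-(f,g).\qedhere
\]
\end{proof}

\subsection{Reducing the Alphabet}

We extend a code $c$ from symbols to strings by concatenation.

\begin{lemma}\label{lem:alphabet}
Fix $0<\eta<1$ and let $\sigma=\lceil2e^2/\eta^2\rceil$. For every alphabet $\Sigma$, one can construct in time $\poly(|\Sigma|)$ a code $c:\Sigma\to[\sigma]^\ell$ with $\ell=O(\log|\Sigma|)$, such that
\[
\lambda(c(x),c(y))\le\lambda(x,y)+2\eta
\]
for all $x,y$ of equal length. If $x,y$ are $(\gamma,\delta)$-aligned, so are $c(x),c(y)$.
\end{lemma}
\begin{proof}
Let $\ell=\lceil\eta^{-1}\log|\Sigma|\rceil$ and $k=\lceil\eta\ell\rceil$. The number of words that have $\LCS$ at least $k$ with a given word is at most
\[
\binom{\ell}{k}^2\sigma^{\ell-k}\le\sigma^\ell\Big(\frac{e^2}{\eta^2\sigma}\Big)^k\le\sigma^\ell2^{-k}.
\]
A greedy search therefore finds $2^k\ge|\Sigma|$ words whose pairwise $\LCS$ is below $\eta\ell$. We use them as codewords.

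Let $|x|=|y|=D$, and consider the used cells of an alignment of $c(x)$ and $c(y)$. They form a chain, so there are fewer than $2D$ of them. The cells $(i,j)$ with $x_i\ne y_j$ hold at most $2\eta\ell D$ matches in total.

View the other used cells as edges of a bipartite graph between rows and columns. A matching in this graph is an alignment of $x$ and $y$. By K\H{o}nig's theorem, at most $\LCS(x,y)$ rows and columns cover all these cells. Each row or column holds at most $\ell$ matches, which proves the inequality. The last claim follows by deleting whole codewords.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $\eta=(\beta-\alpha^3)/6$. Since $\beta<\alpha$, we have $\alpha+\eta<1$. Take the protocol of Theorem~\ref{thm:protocol}, with cost $t$. Apply Theorem~\ref{thm:game} with a parameter within $1/t$ of $\alpha+\eta$. Then apply Lemma~\ref{lem:strings} with $M=t^2$, and Lemma~\ref{lem:alphabet} with $\eta$. The length, the intermediate alphabet and the running time are all $2^{O(t\log t)}=2^{O(\Lambda)}$.

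If $R(a,b)=1$, the strings are $(\alpha+\eta-O(1/t),\,10/t)$-aligned. If $R(a,b)=0$, then
\[
\lambda\le(\alpha+\eta)^3+2\eta+o(1)\le\alpha^3+5\eta+o(1).
\]
For large $S$, these give completeness and soundness. The last statement follows in the same way from the second version of Theorem~\ref{thm:game}, with $\eta=(\beta-\alpha^2)/6$.
\end{proof}

\begin{cor}\label{cor:repeat}
Let $P,R,t$ be as in Theorem~\ref{thm:protocol}, and let $k\ge1$. There are maps $X,Y$ to strings over a large alphabet, with length $D$ and running time $2^{O(kt\log(kt))}$, such that $\lambda(X(a),Y(b))\ge2^{-k-1}$ if $R(a,b)=1$, and $\lambda(X(a),Y(b))\le(1/8+o(1))^k$ otherwise. The $o(1)$ term depends only on $S$.
\end{cor}
\begin{proof}
Pad $t$ to be even and take $\alpha=1/2$ in Theorem~\ref{thm:game}. Play the game $k$ times in a row, with the tuple of the $k$ symbols as output. By backward induction, both values are raised to the power $k$. Apply Lemma~\ref{lem:strings} with $M=20kt$, so that $(1-1/M)^m\ge1/2$.
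\end{proof}

For fixed $0<c<1$, the choice $k=t^{\lceil2/c\rceil}$ gives a ratio above $2^{(\log D)^{1-c}}$, as in \cite{CGLRR19}. The $\LCS$ of a yes-pair is now $D^{1-o(1)}$.

\subsection{Binary Strings}

For $s\in[\sigma]$, let $c(s)=1\,0^s\,1\,0^{2\sigma+1-s}\,1$. This word has length $2\sigma+4$.

\begin{lemma}\label{lem:binary}
For $x,y\in[\sigma]^D$, we have $\ED(c(x),c(y))\ge2(1-\lambda(x,y))D$. If $x,y$ are $(\gamma,\delta)$-aligned, then $\ID(c(x),c(y))\le\big(2(1-\gamma)+(4\sigma+8)\delta\big)D$.
\end{lemma}
\begin{proof}
For the upper bound, delete at most $\delta D$ codewords from each string. Any codeword can be changed into any other by deleting its middle $1$ and inserting it elsewhere.

For the lower bound, an optimal edit sequence splits $c(y)$ as $w_1\cdots w_D$ with $\ED(c(x),c(y))=\sum_i\ED(c(x_i),w_i)$. Call $i$ \emph{good} if its term is at most $1$. It suffices to show that at most $\LCS(x,y)$ indices are good.

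Let $i$ be good and put $s=x_i$. The edit, if there is one, cannot delete or change the middle $1$, since $c(y)$ has no run of $2\sigma+1$ zeros. So $w_i$ contains $1\,0^s\,1$ or $1\,0^{2\sigma+1-s}\,1$. Such an occurrence in $c(y)$ lies inside one codeword $c(y_j)$ and includes its middle $1$. The length of the run forces $y_j=s$. The strings $w_i$ are disjoint and in order, so $j$ increases strictly with $i$. Thus the good indices give an alignment of $x$ and $y$.
\end{proof}

\begin{cor}\label{cor:ed}
Fix $0<\eps<1$, and let $P,R$ be as in Theorem~\ref{thm:gap}. There are maps $X,Y$ to binary strings of a common length $D'$, with length and running time $2^{O(\Lambda)}$, and a number $r=\Theta(D')$, such that
\[
R(a,b)=1\ \Rightarrow\ \ID(X(a),Y(b))\le r,\qquad R(a,b)=0\ \Rightarrow\ \ED(X(a),Y(b))>(3-\eps)r.
\]
With $2-\eps$ in place of $3-\eps$, we can also ensure that any two strings $X(a),X(a')$, and any two strings $Y(b),Y(b')$, have $\ID\le r$.
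\end{cor}
\begin{proof}
The ratio $(1-\alpha^3)/(1-\alpha)$ tends to $3$ as $\alpha\to1$. So we can fix $\alpha^3<\beta<\alpha$ with $(1-\beta)/(1-\alpha)>3-\eps$. This determines $\sigma$. Next fix $\delta$ so small that
\[
2(1-\beta)>(3-\eps)\big(2(1-\alpha)+(4\sigma+8)\delta\big).
\]
Apply Theorem~\ref{thm:gap} and Lemma~\ref{lem:binary}, with $r=(2(1-\alpha)+(4\sigma+8)\delta)D$. For the last statement, use $(1-\alpha^2)/(1-\alpha)\to2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Each listed problem, and each exact $\LCS$ pair problem, reduces to $O(\log d)$ instances of \BPP{} of size $\poly(d)$. This follows from Fact~\ref{fact:nl} and binary search.

Conversely, given an instance of \BPP, apply $X$ to every element of $A$ and $Y$ to every element of $B$. Take $R=P$ for closest pair problems, and the negation of $P$ for furthest pair and diameter. Item 1 follows from Theorem~\ref{thm:gap}. Items 2 and 3 follow from Corollary~\ref{cor:ed}, merging the two lists for diameter. For Item 4, use Corollary~\ref{cor:ed} with $\eps=1/2$. The $\LCS$ is then at least $D'-r/2$ or less than $D'-r$, and $r/D'$ is an absolute constant.

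Each conversion takes time $N\cdot2^{O(\Lambda)}$. If $S=2^{(\log N)^{o(1)}}$, then $2^{O(\Lambda)}=2^{(\log N)^{o(1)}}$ as well.
\end{proof}

\section{Optimality}\label{sec:opt}

For edit distance, the matching algorithms are standard. Fix $a_0\in A$ and $b_0\in B$. Every pair satisfies
\[
\ED(a,b)\le\ED(a,b_0)+\ED(b_0,a_0)+\ED(a_0,b).
\]
So the furthest pair involving $a_0$ or $b_0$ is a $3$-approximation, and it is found in time $N\poly(D)$. Similarly, the string furthest from any fixed string gives a $2$-approximation of the diameter. We now prove the counterpart for $\LCS$.

\subsection{Composing Three Alignments}

\begin{lemma}\label{lem:walk}
Let $H$ be a regular bipartite graph. Give each vertex a string of length $D$, and each edge an alignment of the strings at its ends. Suppose these alignments have average size $\gamma D$. For a walk of three edges starting on the left, let $\theta D$ be the size of the composition of its three alignments. Then $\E\theta\ge\gamma^3$ for a uniformly random such walk.
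\end{lemma}
\begin{proof}
Let $H$ have degree $\Delta$ and $n$ vertices per side. Form a bipartite graph $\widehat H$ whose vertices are pairs (vertex of $H$, position) and whose edges are the matches of all the alignments. It has $nD$ vertices per side and $m=\gamma n\Delta D$ edges.

The sum of $\theta D$ over the $n\Delta^3$ walks in $H$ is the number of three-edge walks in $\widehat H$ that start on the left. Counting these by their middle edge gives $\sum_{uv}\deg u\deg v$. By H\"older's inequality,
\[
m^3\le\Big(\sum_{uv}\deg u\deg v\Big)\Big(\sum_{uv}\frac1{\deg u}\Big)\Big(\sum_{uv}\frac1{\deg v}\Big)\le(nD)^2\sum_{uv}\deg u\deg v.
\]
So the sum is at least $\gamma^3n\Delta^3D$.
\end{proof}

A composition of alignments is an alignment, so $\theta$ is at most the value of $\lambda$ on the two ends of the walk.

\begin{theorem}\label{thm:noreduction}
Let $q$ be a prime. Let $X,Y$ map $\F_q^2$ to strings of a common length, over any alphabet. Suppose that $\lambda(X(x),Y(y))$ is at least $\alpha$ when $R_q(x,y)$ holds, and at most $\beta$ otherwise. Then $\beta\ge\alpha^3-2/q$.

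Similarly, if $\ED(X(x),Y(y))\le r$ whenever $R_q(x,y)$ holds, then some pair outside $R_q$ has distance at most $3r$.
\end{theorem}
\begin{proof}
The graph $H_q$ has no $4$-cycle. Indeed, suppose $(\varphi,u)$ and $(\varphi',u')$ are both adjacent to $(\psi,v)$ and $(\psi',v')$. Then $(\varphi-\varphi')(\psi-\psi')=0$, and two of the vertices coincide.

So the ends of a three-edge walk are adjacent only if the walk immediately reverses one of its steps. This has probability at most $2/q$. Lemma~\ref{lem:walk}, with optimal alignments on the edges, gives $\alpha^3\le\beta+2/q$. For edit distance, apply the triangle inequality to a walk that never reverses.
\end{proof}

The relation $R_q$ and its negation have branching programs of size $\poly(q)$. Hence Theorem~\ref{thm:gap} is false for constants $\beta<\alpha^3$, whatever length, alphabet and running time we allow.

\subsection{An Algorithm Below the Threshold}

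\begin{theorem}\label{thm:algo}
Fix $0\le\beta<\alpha^3\le1$ and put $\eta=\alpha^3-\beta$. Over any alphabet, $(\alpha,\beta)$-\textsf{Furthest} can be solved with probability at least $2/3$ in time $N^{2-c}\poly(D)$, where $c=\Omega(\eta^3/\log(2/\eta))$.
\end{theorem}

\begin{proof}
We look for a pair with $\lambda<\alpha$, and answer that all pairs have $\lambda\ge\alpha$ if we find none. Let
\[
k=\lceil2\eta^{-2}\ln(48/\eta)\rceil,\qquad g=\lceil16\cdot2^k/\eta\rceil.
\]
Duplicate strings so that $N=g^h$. Let $\mu(a,b)$ be the optimal alignment returned by a fixed dynamic program.

\paragraph{The Procedure.}
On two lists $A,B$ of length $n$, a power of $g$, do the following.
\begin{enumerate}
\item Choose uniform $a'\in A$ and $b'\in B$. If $\lambda(a',b')<\alpha$, report this pair and return. If $n=1$, return.
\item Choose $k$ independent uniform positions of $b'$, and give each string a $k$-bit signature. For $a\in A$, a bit is $1$ if its position is matched in $\mu(a,b')$. For $b\in B$, a bit is $1$ if its position is matched in $\mu(a',b')$ to a position that is matched in $\mu(a',b)$. Let $\widehat\theta(a,b)$ be the fraction of bits that are $1$ in both signatures.
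\item Sort each list by signature and cut it into $g$ equal groups. A group is \emph{pure} if all its signatures are equal. Discard a pair of groups if both are pure and their value of $\widehat\theta$ is at least $\beta+\eta/2$. Recurse on all other pairs of groups.
\end{enumerate}
Given $a',b'$, the quantity $\widehat\theta(a,b)$ is an average of $k$ independent bits. Their mean is the value $\theta$ of the walk $a,b',a',b$, and $\theta\le\lambda(a,b)$.

\paragraph{Success Probability.}
Suppose $\lambda(a^*,b^*)\le\beta$. By Hoeffding's inequality, a call containing this pair discards it with probability at most $e^{-k\eta^2/2}\le\eta/48$. If the pair reaches a call with $n=1$, it is reported. So some pair is reported with probability at least $(1-\eta/48)^h$.

\paragraph{Running Time.}
We claim that every call makes at most $(1-\eta/12)g^2$ recursive calls in expectation. Let $\rho$ be the fraction of its pairs with $\lambda<\alpha$. If $\rho\ge\eta/12$, Step 1 alone proves the claim.

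Otherwise, imagine running Steps 2 and 3 regardless of Step 1, which only adds calls. Lemma~\ref{lem:walk} for the complete bipartite graph gives
\[
\E\widehat\theta\ge\alpha^3(1-\rho)^3\ge\beta+3\eta/4,
\]
where the expectation is over a uniform pair and the choices of the call. Since $\widehat\theta\le1$, the expected fraction of pairs with $\widehat\theta\ge\beta+\eta/2$ is at least $\eta/4$. Each list has at most $2^k$ impure groups, and these affect at most a fraction $2\cdot2^k/g\le\eta/8$ of the pairs. So in expectation at least an $\eta/8$ fraction is discarded, and the claim follows.

A call costs $n\poly(D)$ apart from recursion. The expected cost at depth $j$ is therefore at most $((1-\eta/12)g)^jN\poly(D)$. The last level dominates, giving $N^2(1-\eta/12)^h\poly(D)$ in total.

Run the procedure $\lceil3(1-\eta/48)^{-h}\rceil$ times, and stop at ten times the bound on the expected total time. The failure probability is at most $e^{-3}+1/10<1/3$. Since $1-\eta/12\le(1-\eta/16)(1-\eta/48)$, the time is $N^2(1-\eta/16)^h\poly(D)$. This gives $c=\Omega(\eta/\log g)$.
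\end{proof}

Theorems~\ref{thm:class}, \ref{thm:noreduction} and~\ref{thm:algo} together prove Theorem~\ref{thm:intro-gap}.

\subsection{The Length of the Strings}\label{sec:length}

We turned protocols of cost $t$ into strings of length $2^{O(t\log t)}$. The converse holds with a similar loss.

\begin{lemma}\label{lem:converse}
Fix $\eps>0$, and let $x,y$ have length $D=2^h$. There is a protocol of cost $O(\log D\log\log D)$ whose value lies in $[\lambda(x,y)-\eps,\lambda(x,y)]$. Moreover, $\lambda(x,y)$ can be approximated within $\pm2\eps$ in deterministic space $O(\log D\log\log D)$.
\end{lemma}
\begin{proof}
Let $K\ge h/\eps$ be minimal such that $K+1$ is a power of two. Maintain intervals $I$ and $J$ of positions of $x$ and $y$, both initially $[D]$. In each of $h$ rounds, $I$ is cut in half. Merlin names $j\in\{0,\dots,K\}$, and $J$ is cut after its first $\lfloor j|J|/K\rfloor$ positions. A coin then selects both left parts or both right parts. When $I=\{i\}$, Merlin names a position $i'\in J$ and a symbol, and the players check that it equals both $x_i$ and $y_{i'}$.

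For any strategy, the final intervals $J$ are disjoint and ordered like the indices $i$. So the accepting outcomes form an alignment, and the value is at most $\lambda(x,y)$.

Conversely, Merlin can follow an optimal alignment, rounding each cut down to an allowed one. This loses at most $|J|/K$ matches per cut. The intervals $J$ of one round partition $[D]$, so the total loss is at most $hD/K\le\eps D$.

For the space bound, evaluate the game depth-first, rounding values to multiples of $1/K$ in every round. Each round stores $O(\log K)$ bits, and the intervals can be recomputed in space $O(\log D)$.
\end{proof}

Suppose Theorem~\ref{thm:gap} held, for some constant gap, with $\log D=o(\log^2S/\log\log S)$. Pad both strings with unmatched symbols to a power of two. Lemma~\ref{lem:converse} then gives constant-gap protocols of cost $o(\log^2S)$ for all branching programs. If, in addition, the length and the individual symbols were computable in space $o(\log^2S)$, we would get $\NL\subseteq\mathsf{SPACE}[o(\log^2n)]$, improving Savitch's theorem \cite{Sav70}.

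\section{Equivalence in the Data Structure Setting}\label{sec:ds}

\begin{theorem}\label{thm:ds}
Fix $0<\eps<1$. Exact nearest neighbor search under $\ED$ or $\LCS$, on $N$ strings of length $d$, reduces to $(3-\eps)$-approximate nearest neighbor search under $\ED$ on $N$ binary strings of length $D=2^{O((\log d\log\log d)^2)}$. Each query makes $O(\log d)$ approximate queries. The additional time is $2^{O((\log d\log\log d)^2)}$ per stored string and per query.
\end{theorem}
\begin{proof}
By Fact~\ref{fact:nl}, a program of size $\poly(d)$ accepts $(a,(b,k))$ exactly when $\ED(a,b)\le k$. Take the maps of Corollary~\ref{cor:ed} for it, and store $X(a)$ for every database string $a$.

Given $b$ and $k$, query $Y(b,k)$. If some database string is within distance $k$ of $b$, then some stored string is within distance $r$ of $Y(b,k)$. The answer $X(a)$ is then within distance $(3-\eps)r$, which forces $\ED(a,b)\le k$. We test this inequality directly and binary search on $k$. For $\LCS$, use the predicate $\LCS(a,b)\ge k$.
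\end{proof}

The opposite reduction for $\ED$ is trivial, so this completes the proof of Theorem~\ref{thm:intro-ed}.

\section{Derandomization Implies Circuit Lower Bounds}\label{sec:derand}

We use the following result, in the form quoted in \cite[Section 11]{CGLRR19}.

\begin{theorem}[\cite{BV14}]\label{thm:bv}
Let $\mathcal F_n$ be a class of functions on $n$ bits that is efficiently closed under projections. Consider ANDs of $n^{O(1)}$ many ORs, each of three functions from $\mathcal F_{n+O(\log n)}$. Suppose that one can tell acceptance probability $1$ from acceptance probability at most $n^{-10}$ for these, in deterministic time $2^n/n^{\omega(1)}$. Then some function in $\mathsf E^{\mathsf{NP}}$ is not in $\mathcal F_n$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:derand}]
We may assume $\eps,\delta<1$. Let $\mathcal F_n$ be the formulas of size $2^{n^c}$. By balancing and Barrington's theorem \cite{Spi71,Bar89}, a function as in Theorem~\ref{thm:bv} has a branching program $P$ of size $S=2^{O(n^c)}$. Split its variables evenly, and number the assignments to each half by $\Z_N$, where $N=2^{n/2+O(\log n)}$. Since $c<1/2$, we have $2^{O(\Lambda)}=N^{o(1)}$.

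Choose constants as in the proof of Corollary~\ref{cor:ed}. Let $f^u,g^v$ be the tables used in the proof of Theorem~\ref{thm:gap} for the negation of $P$. Add a new first move, a shift over $\Z_N$, and define tables $f,g$ by $f_u=f^u$ and $g_v=g^v$. A maximum over shifts is at least their average, so
\[
\val^+(f,g)=\max_{u,v}\val^+(f^u,g^v),\qquad \val^-(f,g)\ge\E_{u,v}\val^-(f^u,g^v).
\]
If $P$ accepts every input, then $\val^+(f,g)$ obeys the bound for a single no-pair. If $P$ accepts at most an $n^{-10}$ fraction, then $\val^-(f,g)$ obeys the bound for a single yes-pair, up to a factor $1-n^{-10}$. The proof of Theorem~\ref{thm:gap} has constant slack, which absorbs this factor.

Now apply Lemmas~\ref{lem:strings}, \ref{lem:alphabet} and~\ref{lem:binary} as before. The new move multiplies the length by $2MN$ and the intermediate alphabet size by only $2$. In time $N^{1+o(1)}$ we obtain two binary strings, whose edit distance differs between the two cases by a factor greater than $3-\eps$. The assumed algorithm tells the cases apart in time $N^{2-\delta+o(1)}=2^{(1-\delta/2+o(1))n}$, and Theorem~\ref{thm:bv} applies.
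\end{proof}

\begin{thebibliography}{CGLRR19}
\small
\bibitem[AB17]{AB17} A. Abboud and A. Backurs. Towards hardness of approximation for polynomial time problems. ITCS 2017.
\bibitem[Agg26]{Agg26} D. Aggarwal. Unpredictability in fine-grained complexity: The linear and quasilinear witness hypotheses. arXiv:2612.19657, 2026.
\bibitem[AHVW16]{AHVW16} A. Abboud, T. D. Hansen, V. Vassilevska Williams and R. Williams. Simulating branching programs with edit distance and friends. STOC 2016.
\bibitem[AJZ26]{AJZ26} A. Andoni, S. Jiang and S. Zharkov. Approximate orthogonal vectors and diameter via regularity lemma. STOC 2026.
\bibitem[AK10]{AK10} A. Andoni and R. Krauthgamer. The computational hardness of estimating edit distance. SIAM J. Comput. 39(6), 2010.
\bibitem[AKO10]{AKO10} A. Andoni, R. Krauthgamer and K. Onak. Polylogarithmic approximation for edit distance and the asymmetric query complexity. FOCS 2010.
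\bibitem[AR18]{AR18} A. Abboud and A. Rubinstein. Fast and deterministic constant factor approximation algorithms for LCS imply new circuit lower bounds. ITCS 2018.
\bibitem[ARW17]{ARW17} A. Abboud, A. Rubinstein and R. Williams. Distributed PCP theorems for hardness of approximation in P. FOCS 2017.
\bibitem[AW09]{AW09} S. Aaronson and A. Wigderson. Algebrization: A new barrier in complexity theory. ACM Trans. Comput. Theory 1(1), 2009.
\bibitem[AWM60]{AWM60} F. V. Atkinson, G. A. Watterson and P. A. P. Moran. A matrix inequality. Quart. J. Math. 11, 1960.
\bibitem[Bar89]{Bar89} D. A. Barrington. Bounded-width polynomial-size branching programs recognize exactly those languages in $\mathsf{NC}^1$. J. Comput. Syst. Sci. 38(1), 1989.
\bibitem[BCCGP16]{BCCGP16} J. Bootle, A. Cerulli, P. Chaidos, J. Groth and C. Petit. Efficient zero-knowledge arguments for arithmetic circuits in the discrete log setting. EUROCRYPT 2016.
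\bibitem[BDGK24]{BDGK24} S. Bhattacharya, S. Dey, E. Goldenberg and M. Kouck\'y. Many flavors of edit distance. arXiv:2410.09877, 2024.
\bibitem[BV14]{BV14} E. Ben-Sasson and E. Viola. Short PCPs with projection queries. ICALP 2014.
\bibitem[CGLRR19]{CGLRR19} L. Chen, S. Goldwasser, K. Lyu, G. N. Rothblum and A. Rubinstein. Fine-grained complexity meets IP = PSPACE. SODA 2019. arXiv:1805.02351.
\bibitem[Che18]{Che18} L. Chen. On the hardness of approximate and exact (bichromatic) maximum inner product. CCC 2018.
\bibitem[GKR15]{GKR15} S. Goldwasser, Y. T. Kalai and G. N. Rothblum. Delegating computation: Interactive proofs for muggles. J. ACM 62(4), 2015.
\bibitem[Gor26]{Gor26} E. Gorbachev. Factor three approximation for edit distance. arXiv:2610.01311, 2026.
\bibitem[Imm88]{Imm88} N. Immerman. Nondeterministic space is closed under complementation. SIAM J. Comput. 17(5), 1988. Proved independently by R. Szelepcs\'enyi, Acta Informatica 26, 1988.
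\bibitem[KN06]{KN06} S. Khot and A. Naor. Nonembeddability theorems via Fourier analysis. Math. Ann. 334, 2006.
\bibitem[LFKN92]{LFKN92} C. Lund, L. Fortnow, H. Karloff and N. Nisan. Algebraic methods for interactive proof systems. J. ACM 39(4), 1992.
\bibitem[MR26]{MR26} X. Mao and A. Rubinstein. Approximation schemes for edit distance and LCS in quasi-strongly subquadratic time. arXiv:2603.29702, 2026.
\bibitem[Ope26]{Ope26} OpenAI. An almost-linear approximation scheme for edit distance. Preprint, github.com/openai/math, September 2026.
\bibitem[OR07]{OR07} R. Ostrovsky and Y. Rabani. Low distortion embeddings for edit distance. J. ACM 54(5), 2007.
\bibitem[RSSS19]{RSSS19} A. Rubinstein, S. Seddighin, Z. Song and X. Sun. Approximation algorithms for LCS and LIS with truly improved running times. FOCS 2019.
\bibitem[Rub18]{Rub18} A. Rubinstein. Hardness of approximate nearest neighbor search. STOC 2018.
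\bibitem[Sav70]{Sav70} W. J. Savitch. Relationships between nondeterministic and deterministic tape complexities. J. Comput. Syst. Sci. 4(2), 1970.
\bibitem[Spi71]{Spi71} P. M. Spira. On time-hardware complexity tradeoffs for Boolean functions. 4th Hawaii Symposium on System Sciences, 1971.
\end{thebibliography}

\end{document}
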